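\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}
\hypersetup{colorlinks=true, citecolor=blue}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Mb}{\overline{M}}
\newcommand{\sMb}{\overline{\mathcal M}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\fm}{\mathfrak m}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\pD}{{}^{p}\!D}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Spec}{Spec}
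\DeclareMathOperator{\Fr}{Fr}

\begin{document}

\title{Artin vanishing on the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a constructible sheaf with $d$-dimensional support on the moduli space of closed Riemann surfaces of genus $g$ has no cohomology above degree $d+g-2$. This is the sharp bound predicted by Looijenga's conjecture on affine coverings, and it extends Harer's bound of $4g-5$ from moduli space to all of its subvarieties. In large characteristic, we also show that the coherent cohomological dimension of moduli space is at most $g-2$.
\end{abstract}

\maketitle

\section{Introduction}

The moduli space $M_g$ of closed Riemann surfaces of genus $g\geq 2$ has real dimension $6g-6$, yet Harer showed that the mapping class group has virtual cohomological dimension only $4g-5$ \cite{Harer}. One would like to see this number in the geometry of $M_g$ itself. Schmutz Schaller's Morse theory of the systole function \cite{Schmutz} would explain it if every critical point had index at least $2g-1$. Fortier Bourque ruled this out by finding critical points whose index is an arbitrarily small fraction of the genus \cite{FB}. Thurston's set of surfaces with filling systoles is too large as well \cite{FB2,Mathieu}, although a spine of dimension $4g-5$ inside it is proposed in \cite{Irmer}.

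Algebraic geometry offers another explanation, which starts from the equality $4g-5=(3g-3)+(g-2)$. An affine variety of dimension $d$ has no cohomology above degree $d$, so a union of $q+1$ affine open sets has none above degree $d+q$. Looijenga conjectured that $M_g$ is a union of $g-1$ affine open sets (see \cite{HL,RV}). This would account for Harer's bound and for Diaz's theorem that complete subvarieties of $M_g$ have dimension at most $g-2$ \cite{Diaz}. It also makes a prediction about every other subvariety.

The conjecture is known for $g\leq 5$ \cite{FP}. It has two cohomological forms, one for constructible sheaves and one for coherent sheaves. Mondello bounded the Dolbeault cohomological dimension of $M_g$ by $2g-2$, where the expected value is $g-2$ \cite{Mondello}. The constructible form was announced by Looijenga in \cite{Lo12}. To the best of our knowledge, that preprint was withdrawn and no proof has appeared.

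Our main result is the constructible form in every genus. In the statement, stalks can be finitely generated abelian groups or finite-dimensional vector spaces over any field, and the strata are algebraic.

\begin{thm}\label{thm:main}
Let $g\geq 2$ and let $\cF$ be a constructible sheaf on the complex variety $M_g$. Then
\[
H^i(M_g,\cF)=0\quad\text{for all } i>\dim\supp\cF+g-2 .
\]
The same holds on $M_{g,n}$ for every $n\geq1$, with $g-1$ in place of $g-2$.
\end{thm}

The constant $g-2$ is optimal, since the level covers of $M_g$ have rational cohomology in degree $4g-5$ \cite{FuPu}. Taking direct images gives the following.

\begin{cor}\label{cor:sub}
Let $X$ be a complex variety of dimension $d$ with an affine morphism to $M_g$, for instance a closed subvariety of a finite cover. Then $X$ has no cohomology above degree $d+g-2$ with coefficients in any local system of finite rank.
\end{cor}

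When $X$ covers $M_g$, this is Harer's bound for coefficients of finite rank. When $X$ is complete, the inequality $2d\leq d+g-2$ is Diaz's theorem. Neither result is used in the proof.

We obtain Theorem~\ref{thm:main} by reduction to positive characteristic, where we can prove the coherent form too.

\begin{thm}\label{thm:charp}
For every $g\geq2$, there is a number $p_0$ such that over any field of characteristic $p\geq p_0$, every quasi-coherent sheaf $\cF$ on $M_g$ satisfies $H^i(M_g,\cF)=0$ for all $i>g-2$. The same holds on $M_{g,n}$ for every $n\geq1$, with $g-1$ in place of $g-2$.
\end{thm}

We do not obtain the affine covering itself, nor the coherent form in characteristic zero.

\subsection*{Organization}
In Section~\ref{sec:excess}, we introduce an invariant $\delta$ that measures how far a variety is from being affine. Adding two points $x$ and $y$ to the curve raises $\delta$ by exactly $2$, so the aim is to bound it by $g$ on the resulting space. In Section~\ref{sec:contraction}, we map this space to Keel's contraction \cite{Keel}, which only exists in positive characteristic.

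The target of the contraction is treated in Sections~\ref{sec:heights} and~\ref{sec:base}. Its ample class differs from the height of $x-y$ in the Jacobian by a boundary term, and we cut it with pullbacks of hyperplanes under large multiples of $x-y$. The Abel--Jacobi map is used in a related way by Looijenga \cite{Lo95} and by Grushevsky and Krichever \cite{GK}, and the cutting argument is modelled on K\"uronya's \cite{Kuronya}. In Section~\ref{sec:fibers}, we adapt Keel's use of the Frobenius map to retract a neighborhood of each fiber onto a product of moduli spaces. The theorems follow by induction in Section~\ref{sec:conclusion}.

\section{Excess and cohomological dimension}\label{sec:excess}

A \emph{variety} is a separated scheme of finite type over an algebraically closed field $k$. Line bundles are written additively. We write $M_{g,n}\subset\Mb_{g,n}$ for the coarse moduli spaces and $\sMb_{g,n}$ for the stack.

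\subsection*{Artin's theorem}
Fix a prime $\ell$ invertible in $k$. Until Section~\ref{sec:conclusion}, constructible sheaves are \'etale sheaves of $\F_\ell$-vector spaces. Let $\pD^{\leq q}(X)$ be the class of bounded constructible complexes $K$ on $X$ such that $\dim\supp\mathcal H^j(K)\leq q-j$ for every $j$. We use three facts from \cite[4.1.1, 4.2.4 and 4.1.6]{BBD}.
\begin{enumerate}[(A)]
\item If $h$ is an affine morphism, then $Rh_*$ preserves $\pD^{\leq q}$.
\item If $h$ is proper with fibers of dimension at most $d$, then $Rh_*$ sends $\pD^{\leq q}$ into $\pD^{\leq q+d}$.
\item A complex $K$ lies in $\pD^{\leq q}(X)$ if and only if $H^i(X',K)=0$ for every $i>q$ and every affine variety $X'$ \'etale over $X$.
\end{enumerate}

\begin{defn}
The \emph{excess} $\ex(X)$ is the least $q$ such that
\[
H^i(X\times V,\cF)=0\quad\text{for } i>q+\dim\supp\cF,
\]
for every affine variety $V$ and every constructible sheaf $\cF$ on $X\times V$. The \emph{cohomological dimension} $\cd(X)$ is the least $q$ such that $H^i(X,\cF)=0$ for $i>q$ and every quasi-coherent sheaf $\cF$. The letter $\delta$ stands for either $\ex$ or $\cd$, and $\delta(\emptyset)=-\infty$.
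\end{defn}

Equivalently, $\ex(X)\leq q$ if complexes in $\pD^{\leq0}(X\times V)$ have no cohomology above degree $q$. Both invariants are finite because $X$ has a finite affine cover. The excess can be tested on generic sheaves, as follows.

\begin{lem}\label{lem:test}
Suppose that for every affine $V$ and every irreducible closed $W\subset X\times V$, there is a proper, generically finite surjection $\pi:W'\to W$ with $W'$ integral, and a dense open set $j:U\to W'$, such that $H^i(W',j_!\cG)=0$ for every constructible $\cG$ on $U$ and every $i>q+\dim W$. Then $\ex(X)\leq q$.
\end{lem}

\begin{proof}
Assume that $e=\ex(X)>q$. Pick $\cF$ with $d$-dimensional support and $H^{e+d}(X\times V,\cF)\neq0$. On sheaves with support of dimension at most $d$, the functor $H^{e+d}$ is right exact, and it kills those with support of smaller dimension.

Each $d$-dimensional component $W$ of the support has a dense open subset $W_0$ that misses the other components, and over which $\pi$ is a composite of a finite \'etale map and a universal homeomorphism. We may assume that $\pi^{-1}(W_0)\subset U$. Let $\cG$ be the pullback of $\cF$ to $\pi^{-1}(W_0)$, extended by zero. The trace is a map $R\pi_*j_!\cG=\pi_*j_!\cG\to\cF$ which is onto over $W_0$. The sum of these maps over all $W$ is therefore onto in $H^{e+d}$. Its source has no cohomology in that degree, which is a contradiction.
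\end{proof}

\begin{lem}\label{lem:formal}
The invariant $\delta$ has the following properties.
\begin{enumerate}[\rm(a)]
\item If $X'\to X$ is affine, then $\delta(X')\leq\delta(X)$. In particular, $\delta$ vanishes on non-empty affine varieties.
\item If $X'\to X$ is finite and surjective, then $\delta(X')=\delta(X)$.
\item If $X'\to X$ is smooth and proper with non-empty connected fibers of dimension $d$, then $\delta(X')=\delta(X)+d$.
\item Let $h:X\to T$ be a morphism. Suppose that each closed point $t\in T$ has an affine \'etale neighborhood $T'$ with $\delta(X\times_TT')\leq c(t)$. Let $T_0=T$, and for $b\geq1$ let $T_b\subset T$ be a closed set containing every $t$ with $c(t)\geq b$. Then $\delta(X)\leq\max_{b\geq0}(b+\delta(T_b))$.
\item $\delta(X\times X')\leq\delta(X)+\delta(X')$.
\end{enumerate}
\end{lem}

\begin{proof}
For $\cd$, part (a) is clear and (b) is \cite[Proposition 1.1]{Hartshorne}. Part (c) follows from the Leray spectral sequence and the fact that the $d$-th direct image of the relative canonical bundle is $\cO$. In (d), the sheaf $R^bh_*\cF$ is supported on $T_b$. It is thus a filtered union of successive extensions of coherent sheaves on $T_b$, and the Leray spectral sequence applies again.

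For $\ex$, part (a) follows from (A). Part (b) follows from (a) and Lemma~\ref{lem:test}, with $W'$ a component of the preimage of $W$.

The upper bound in (c) is (B). For the lower bound, let $e=\ex(X)$ and take $K\in\pD^{\leq0}(X\times V)$ with $H^e(K)\neq0$. If $h$ is the given map, then $K\otimes\tau_{<2d}Rh_*\F_\ell$ lies in $\pD^{\leq 2d-1}$. Hence the trace $H^{e+2d}(h^*K)\to H^e(K)$ is onto, while $h^*K[d]\in\pD^{\leq0}$.

In (d), let $K\in\pD^{\leq0}(X\times V)$ and let $Q$ be its direct image on $T\times V$. By (A) and (C), the restriction of $Q$ to $T'\times V$ lies in $\pD^{\leq c(t)}$. The $b$-th perverse cohomology sheaf of $Q$ is thus supported on $T_b\times V$ for $b\geq1$, and we conclude with the perverse Leray spectral sequence.

In both cases, (e) follows from (a) and (d).
\end{proof}

The spaces $M_{0,n}$ and $M_{1,n}$ are affine. For $g\geq2$ and $n\geq1$, the forgetful map $M_{g,n}\to M_{g,1}$ is affine. Applying (b) and (c) to the universal curve over a level cover, we get
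\begin{equation}\label{eq:points}
\delta(M_{g,n})\leq\delta(M_{g,1})=\delta(M_g)+1 .
\end{equation}

\section{The contraction}\label{sec:contraction}

Fix $g\geq2$. Until the end of Section~\ref{sec:fibers}, the field $k$ has characteristic $p$, where $p$ is large enough that for all $h\leq g$ and $m\leq 6g$:
\begin{itemize}
\item stable curves of genus $h$ with $m$ unordered marked points have automorphism groups of order prime to $p$;
\item $H^1(\sMb_{h,m},\cO)=0$.
\end{itemize}
The second condition holds in characteristic zero because the first Betti number of $\Mb_{h,m}$ vanishes \cite{AC}. It holds for large $p$ by semicontinuity.

\subsection*{Marked components}
Call the two marked points on $\Mb_{g,2}$ by the names $x$ and $y$. Let $\psi_x$ and $\psi_y$ be their cotangent line bundles and let $A=\psi_x+\psi_y$.

Let $M^+\subset\Mb_{g,2}$ be the open set where $x$ and $y$ lie on the same irreducible component. We call this the \emph{marked component}. Its normalization carries \emph{special points}, namely $x$, $y$ and the preimages of the nodes. The union of the other components splits into connected \emph{unmarked pieces}. The $i$-th piece has arithmetic genus $h_i$ and meets the marked component at $m_i$ points, so it defines a point in $\Mb_{h_i,m_i}$. If the marked component has geometric genus $g_0$, then
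\begin{equation}\label{eq:genus}
g_0+\sum_i h_i\leq g .
\end{equation}
We have $h_i=g$ only on the boundary divisor $\Delta$ where the marked component is rational with exactly three special points.

We need the following result \cite[Theorem 0.4 and Section 4]{Keel}.

\begin{thm}[Keel]
In positive characteristic, each cotangent line bundle on $\Mb_{h,m}$ is semiample, and has positive degree on every complete irreducible curve that meets $M_{h,m}$.
\end{thm}

Let $f:\Mb_{g,2}\to Z$ be the morphism with connected fibers defined by the large multiples of $A$. A positive multiple of $A$ is the pullback of an ample line bundle $L$ on $Z$. Some multiple of $\psi_x$ is also pulled back from $Z$, since $\psi_x$ is semiample and has degree zero on the curves that $f$ contracts.

By Keel's theorem, $f$ contracts a complete curve if and only if the normalizations of the components containing $x$ and $y$, with their special points, have constant moduli along it. Hence $M^+$ is the preimage of an open set $Z^+\subset Z$. The fiber through a point of $M^+$ is the image of $\prod_i\Mb_{h_i,m_i}$ under the map that glues arbitrary unmarked pieces of the given types to a fixed marked component. In particular, $\Delta$ is contracted to a point $z_0$.

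\subsection*{The two estimates}
Let $Z_\gamma\subset Z^+$ be the closed set where the marked component has geometric genus at most $\gamma$. Let $Y\subset M^+$ be the complement in $\Mb_{g,2}$ of all the boundary divisors other than $\Delta$. This is the coarse space of the fiber square of the universal smooth curve, so Lemma~\ref{lem:formal} gives
\begin{equation}\label{eq:Y}
\delta(Y)=\delta(M_g)+2 .
\end{equation}
We will bound $\delta(Y)$ by means of the map $Y\to Z^+$ and the next two propositions.

\begin{prop}\label{prop:base}
We have $\delta(Z_\gamma)\leq\gamma$ for every $\gamma\geq0$.
\end{prop}

\begin{prop}\label{prop:fiber}
Every closed point $z\in Z^+$ has an affine \'etale neighborhood $Z'$ such that
\[
\delta(Y\times_ZZ')\leq\sum_i\delta(M_{h_i,m_i}),
\]
where the $(h_i,m_i)$ are the types of the unmarked pieces over $z$.
\end{prop}

\section{Heights}\label{sec:heights}

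In this section, $V$ is an affine variety and $X$ is a normal integral variety, projective over $V$. It carries a generically smooth family of stable pointed curves of genus $\gamma$, with $x$ and $y$ among the marked points. We assume that a multiple of $A=\psi_x+\psi_y$ is the pullback of an ample line bundle under a generically finite morphism of projective $V$-schemes. For any variety over $X$, a superscript $+$ denotes the open set where $x$ and $y$ lie on the same component.

\begin{prop}\label{prop:divisors}
After replacing $X$ with a normal blow-up, the complement of $X^+$ is the support of an effective Cartier divisor $D$, and there is a proper closed subset $B_0\supset D$ with the following property.

Let $B$ be an effective Cartier divisor whose support contains $B_0$, and let $U=X\setminus B$. There is an integer $\kappa\geq1$ such that for every $n\geq1$, we can find a normal variety $X_n$, a projective birational map $X_n\to X$ that is an isomorphism over $U$, a finite map $X_n\to\PP^\nu\times V$, and a Cartier divisor $E_n$ on $X_n$ supported over $B$, satisfying:
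\begin{enumerate}[\rm(i)]
\item $E_n\geq nD-\kappa B$;
\item $E_n\leq -B$ on $X_n^+$;
\item $E_n-nA$ is ample on the intersection of $\gamma$ general hyperplanes.
\end{enumerate}
\end{prop}

\subsection*{Resistance}
Blow up $X$ so that $D$ exists. Let $v$ be a divisorial valuation centered on $X$. Turn the dual graph of the curve over its center into an electrical network, by giving resistance $v(t)$ to a node with local equation $zw=t$. Let $r(v)$ be the effective resistance between the vertices that carry $x$ and $y$.

\begin{lem}\label{lem:resistance}
If $v(D)=0$, then $r(v)=0$. There is a constant $c>0$ such that $r(v)\geq c\,v(D)$ for all $v$.
\end{lem}

\begin{proof}
The first claim is clear. For the second, we can work on one of finitely many \'etale charts, with smoothing parameters $t_e$. For each set $\Gamma$ of nodes that separates $x$ from $y$, let $I_\Gamma=(t_e)_{e\in\Gamma}$. The product of these ideals vanishes on $D$, so $v(D)$ is at most a constant times $\max_\Gamma v(I_\Gamma)$. On the other hand, a unit current from $x$ to $y$ has strength at least $1/|\Gamma|$ on some edge of $\Gamma$. Its energy is $r(v)$, so $r(v)\geq v(I_\Gamma)/|\Gamma|^2$.
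\end{proof}

Over the locus where the curve is smooth, let $J$ be its Jacobian and let $s=[x-y]$. Let $\Theta$ be the line bundle on $J$ whose fiber at a divisor class $\xi$ is the dual of the Deligne pairing $\langle\xi,\xi\rangle$. It represents twice the principal polarization, and there are canonical isomorphisms $[N]^*\Theta\cong N^2\Theta$ and $s^*\Theta\cong A$.

We use the standard formula for local N\'eron heights on a semistable curve (see \cite{MB,Zhang,HdJ}). It says that N\'eron's canonical norm on the line $s^*\Theta$ at $v$ is the norm given by the model $A-r(v)$. Here the canonical norm is the one obtained from any model of $\Theta$ by Tate's limit process. The term $r(v)$ comes from the vertical divisor that must be added to $x-y$ to make its degree zero on every component.

\subsection*{Construction of the divisors}

\begin{proof}[Proof of Proposition~\ref{prop:divisors}]
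Over a dense open subset of $X$, embed $J$ in a projective space by $2\Theta$. After a further blow-up of $X$, the closure $\overline J$ is flat over $X$. Its fibers then have dimension $\gamma$, and it carries a line bundle $\Lambda$ extending $2\Theta$. Let $H$ be an ample line bundle on $X$. Our assumption on $A$ gives an integer $a$ and an effective Cartier divisor $G\sim aA-H$. Let $B_0$ be the union of $D$, $G$ and the complement of the open subset above. Fix $B$ as in the statement.

Embed $\overline J$ in $\PP^\nu\times V$. The hypersurfaces of degree $e$ containing a given variety of positive dimension have codimension at least $e+1$. Thus, after a Veronese embedding of degree at least $\dim X$, the intersection of $\overline J$ with $\gamma$ general hyperplanes is finite over $X$. Any fixed line bundle on $\overline J$ becomes ample on this intersection once we add a large multiple of $H$. One multiple works for all general choices of hyperplanes, because the intersections form a single family that is finite over $X\times\Omega$, with $\Omega$ an affine open subset of the parameter space.

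For $N\geq1$, let $X_{(N)}$ be the normalization of the closure in $\overline J$ of the section $Ns$ over $U$. The isomorphism $\Lambda\cong 2N^2A$ over $U$ defines a Cartier divisor
\[
R_N\sim 2N^2A-\Lambda
\]
on $X_{(N)}$, supported over $B$. We claim that there is an integer $\kappa_0$, independent of $N$ and $v$, such that
\begin{equation}\label{eq:tate}
|v(R_N)-2N^2r(v)|\leq\kappa_0\,v(B).
\end{equation}
Indeed, consider the closure of the graph of $[2]$ in $\overline J\times_X\overline J$. The isomorphism $[2]^*\Lambda\cong4\Lambda$ over $U$ has zeros and poles bounded by a multiple of $B$ on this closure. Summing Tate's geometric series, the valuation defined by $\Lambda$ differs from the canonical one by at most $\kappa_0v(B)$, at every point of $J$ over the function field. At the point $Ns$, the canonical one is given by $2N^2(A-r(v))$. This proves \eqref{eq:tate}.

Choose $b\geq0$ such that $bH-(\kappa_0+1)B-\Lambda$ is ample on the general intersection above, and let
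\[
E=R_N-(\kappa_0+1)B-bG\ \sim\ (2N^2-ab)A+\bigl(bH-(\kappa_0+1)B-\Lambda\bigr).
\]
By \eqref{eq:tate} and Lemma~\ref{lem:resistance},
\[
2N^2c\,v(D)-\kappa\,v(B)\leq v(E)\leq 2N^2r(v)-v(B),
\]
where $\kappa$ does not depend on $N$. Given $n$, choose $N$ with $2N^2c\geq n$ and $2N^2-ab\geq n$, and set $X_n=X_{(N)}$ and $E_n=E$. As $X_n$ is normal, the last display gives (i) and (ii). Property (iii) holds since $A$ is semiample.
\end{proof}

\section{The base}\label{sec:base}

In this section, we prove Proposition~\ref{prop:base}. Let $V$ be affine, let $W\subset Z_\gamma\times V$ be closed and irreducible, and let $\overline W$ be its closure in $Z\times V$.

There is a projective, generically finite surjection $\pi:X\to\overline W$, with $X$ normal and integral, that lifts to the stack $\sMb_{g,2}\times V$. Enlarging the function field and blowing up, we may assume that the normalization of the generic marked component, with its special points labelled, extends to a stable family over $X$, and likewise for the unmarked pieces. Gluing these families gives back the original one, because the moduli stack is separated.

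The family of marked components then satisfies the hypotheses of Section~\ref{sec:heights}, with $X^+=\pi^{-1}(W)$. We may assume that its genus is exactly $\gamma$, as a smaller genus gives a better bound. We keep the notation of Proposition~\ref{prop:divisors}.

\subsection*{Constructible sheaves}
For a Cartier divisor $E$ on an integral variety $T$, let
\[
T[E]=\Spec_T\sum_{a\geq0}\cO(aE),
\]
the sum being taken inside the function field. If $E$ has local equation $\varphi$, then $T[E]$ is obtained by adjoining $1/\varphi$. The map $T[E]\to T$ is affine and is an isomorphism over any open set where $E\leq0$. Every valuation centered on $T[E]$ satisfies $v(E)\leq0$. Lastly, $T[E]$ is a closed subvariety of the total space of $\cO(-E)$, and meets the zero section only over the support of $E$.

\begin{lem}\label{lem:cut}
Let $T$ be a variety with a finite map to $\PP^\nu\times V$. Let $E$ be a line bundle on $T$ which is ample on the intersection of $\gamma$ general hyperplanes, and let $S$ be the total space of $-E$. If $K\in\pD^{\leq0}(S)$ vanishes along the zero section, then $H^i(S,K)=0$ for all $i>\gamma$.
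\end{lem}

\begin{proof}
If $\gamma=0$, then $S$ maps properly to the affine cone $\Spec\bigoplus_{a\geq0}H^0(T,aE)$, and this map is an open embedding away from the zero section. The direct image of $K$ thus lies in $\pD^{\leq0}$, and (A) applies.

If $\gamma>0$, let $\iota:S'\to S$ be the preimage of a general hyperplane. The universal hyperplane is smooth over $S$, so the generic base change theorem \cite[Th\'eor\`eme 1.9]{Deligne} gives $\iota^!K\cong\iota^*K(-1)[-2]$. Moreover, $\iota^*K[-1]$ lies in $\pD^{\leq0}(S')$ and vanishes along the zero section. By induction, $\iota^!K$ has no cohomology above degree $\gamma$. Since $S\setminus S'$ is affine, the localization sequence finishes the proof.
\end{proof}

Choose any $B$ as in Proposition~\ref{prop:divisors} and let $\cG$ be a constructible sheaf on $U$. We write $j_!\cG$ for its extension by zero to any variety over $X$ that is isomorphic to $U$ over $U$. Note that $X^+$ is an open subset of $X[nD-B]$.

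\begin{lem}\label{lem:limit}
Every class in $H^i(X^+,j_!\cG)$ extends to $X[nD-B]$ for some $n$.
\end{lem}

\begin{proof}
Let $d$ and $t$ be local equations for $D$ and $B$. The varieties $X[nD-B]$ form an inverse system with affine transition maps. The limit $X_\infty$ is obtained by adjoining $t/d^n$ for all $n$. As \'etale cohomology commutes with such limits, it suffices to show that restriction from $X_\infty$ to its open subset $X^+=\{d\neq0\}$ is an isomorphism on the cohomology of $j_!\cG$.

Let $R$ be a strictly henselian local ring of $X_\infty$ at a point where $d=0$. We have to show that $j_!\cG$ has no cohomology on $\Spec R[1/d]$. The ideal $I\subset R$ generated by all the $t/d^n$ is proper, and multiplication by $d$ is bijective on it. Hence $I$ is also an ideal of $R[1/d]$. Whether a pair is henselian depends only on the ideal, viewed as a ring without unit \cite{Gabber92}, so $(R[1/d],I)$ is henselian. By Gabber's affine base change theorem \cite{Gabber94}, the cohomology of $R[1/d]$ equals that of $R[1/d]/I$. The sheaf $j_!\cG$ is zero on the latter, since $t\in I$.
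\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:base} for $\delta=\ex$]
By Lemma~\ref{lem:test}, it is enough to show that $H^i(X^+,j_!\cG)=0$ for $i>\gamma+\dim X$. A class in this group extends to some $X[nD-B]$ by Lemma~\ref{lem:limit}.

Let $T$ be the normalization of $X_{\kappa n}[E_{\kappa n}]$. By (i), every prime divisor $v$ of $T$ satisfies $n\,v(D)\leq v(B)$, so $T$ maps to $X[nD-B]$. By (ii), $T$ contains $X_{\kappa n}^+$ as an open subset. By (iii) and Lemma~\ref{lem:cut}, applied to the direct image of $j_!\cG[\dim X]$, we have $H^i(T,j_!\cG)=0$. Our class therefore vanishes on $X_{\kappa n}^+$. The map $X_{\kappa n}^+\to X^+$ is proper and is an isomorphism over $U$, so it induces an isomorphism on the cohomology of $j_!\cG$. Hence the class is zero.
\end{proof}

\subsection*{Coherent sheaves}
Now $V$ is a point. The counterpart of Lemma~\ref{lem:cut} is due to K\"uronya \cite{Kuronya}. We include its short proof, which works in any characteristic.

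\begin{lem}\label{lem:cutcoh}
Let $T$ be a variety with a finite map to $\PP^\nu$, and let $E$ be a line bundle which is ample on the intersection of $\gamma$ general hyperplanes. Then $H^i(T,aE)=0$ for all $i>\gamma$ and all large $a$.
\end{lem}

\begin{proof}
Let $H$ be the hyperplane class. We show that $H^i(T,aE+bH)=0$ for $i>\gamma$, for all large $a$ and all $b\geq0$. If $\gamma=0$, this is Fujita's vanishing theorem. Otherwise, the statement for a general hyperplane section shows that $H^i(T,aE+bH)$ injects into $H^i(T,aE+(b+1)H)$. These groups are zero for large $b$ by Serre's theorem.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:base} for $\delta=\cd$]
By noetherian induction, we may assume that all proper closed subsets of $W$ have $\cd\leq\gamma$. Suppose that $q=\cd(W)>\gamma$. Then every generically surjective map of coherent sheaves on $W$ is onto in $H^q$.

We first show that each class in $H^q(W,mL)$, for any $m\in\mathbb Z$, is killed by a power of the absolute Frobenius map $\Fr$. Choose an effective Cartier divisor $B$ on $\overline W$ that contains $\pi(B_0)$, and outside of which $\pi$ is finite and $\cO\to\pi_*\cO$ splits. We also write $B$ for its pullback to $X$.

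Our class lifts to some $\alpha\in H^q(W,mL-B)$. The pullback of $\alpha$ to $X^+$ extends to $H^q(X,mL+n_0D-B)$ for some $n_0$. Let $P\geq\kappa$ be a power of $p$. By (i) and (iii), we can choose $n$ so that $E_n\geq P(n_0D-B)$ and so that $E_n+PmL$ is ample on the intersection of $\gamma$ general hyperplanes. The $Pp^e$-th Frobenius power of the extended class has an image in
\[
H^q\bigl(X_n,\,p^e(E_n+PmL)\bigr),
\]
and this group is zero for large $e$ by Lemma~\ref{lem:cutcoh}. By (ii), the same power of $\alpha$ therefore vanishes in $H^q(X_n^+,Pp^emL-p^eB)$.

Let $\pi_n:X_n\to\overline W$ be the projection. For large $a$, the splitting outside $B$ extends to a map $R\pi_{n*}\cO(-aB)\to\cO$, whose composite with $\cO(-aB)\to R\pi_{n*}\cO(-aB)$ is the inclusion. Applying this map with $p^e\geq a$, we find that the $Pp^e$-th Frobenius power of the original class is zero in $H^q(W,Pp^emL)$, as required.

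Next, since $\overline W$ is integral, there is an integer $b$ and a map $\varphi:\Fr_*\cO\to bL$ with $\sigma=\varphi(1)\neq0$. For every $e\geq1$, there is then a map $\varphi_e:\Fr^e_*\cO\to2bL$ with $\varphi_e(1)=\sigma^2$. Namely, take $\varphi_1=\sigma\varphi$, and let $\varphi_{e+1}$ be the composite
\[
\Fr^{e+1}_*\cO\xrightarrow{\Fr_*\varphi_e}\Fr_*(2bL)\xrightarrow{\sigma^{p-2}}\Fr_*(pbL)=\Fr_*\cO\otimes bL\xrightarrow{\ \varphi\ }2bL .
\]
Thus multiplication by $\sigma^2$ from $H^q(W,mL)$ to $H^q(W,(m+2b)L)$ factors through every power of Frobenius, so it is zero. It is also onto. Hence $H^q(W,mL)=0$ for every $m$. Every coherent sheaf on $W$ is a quotient of a sum of such line bundles, which contradicts $\cd(W)=q$.
\end{proof}

\section{The fibers}\label{sec:fibers}

In this section, we prove Proposition~\ref{prop:fiber}. The idea is to cut the marked component out of the curves near the fiber over $z$ and to cap off what remains with disks. To do this we need coordinates on the marked component that vary algebraically, and these exist after pulling back by Frobenius.

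\subsection*{Framing}
Choose an affine neighborhood $Z_{\rm aff}\subset Z^+$ of $z$ over which some multiple $n\psi_x$ is trivialized. Let $\cT\to Z_{\rm aff}$ be the stack of curves in $f^{-1}(Z_{\rm aff})$ together with a tangent vector at $x$ whose $n$-th power is $1$. It is tame, proper over $Z_{\rm aff}$, and finite and surjective over $\sMb_{g,2}\times_ZZ_{\rm aff}$.

An automorphism of order prime to $p$ that fixes a point and a tangent vector on a smooth connected curve is trivial. Gluing unmarked pieces to a fixed framed marked component is therefore a closed embedding of $\prod_i\sMb_{h_i,m_i}$ in $\cT$. By the description of the fibers of $f$, each reduced geometric fiber of $\cT\to Z_{\rm aff}$ is a disjoint union of such products. In particular,
\begin{equation}\label{eq:H1}
H^1(\cO)=0\text{ on every reduced geometric fiber of }\cT\to Z_{\rm aff}.
\end{equation}

Let $(R,\fm)$ be the completed local ring of $Z$ at $z$. We treat the connected components of $\cT\times_Z\Spec R$ one at a time. Let $\cT_R$ be one of them and let $F\cong\prod_i\sMb_{h_i,m_i}$ be its reduced closed fiber. A hat denotes $\fm$-adic completion.

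Over $F$, the normalization of the marked component is a constant curve $\Sigma$. Choose a non-empty affine open set $\Sigma'\subset\Sigma$ that avoids the special points and has an \'etale coordinate $u:\Sigma'\to\mathbb A^1$. Let $\cU$ be the open part of the universal curve over $\widehat{\cT}_R$ with underlying space $F\times\Sigma'$. It is a smooth formal deformation of the constant family $F\times\Sigma'$.

\begin{lem}\label{lem:trivial}
The pullback of $\cU$ by some power of the absolute Frobenius of $\widehat{\cT}_R$ is isomorphic to a constant family, compatibly with the given isomorphism over $F$.
\end{lem}

\begin{proof}
Say that a stack $S$ finite over $\cT_R$ is \emph{good} if the conclusion holds over $\widehat S$. We show by noetherian induction that the reduced preimage $\cT_Q$ of every closed set $Q\subset\Spec R$ is good. The lemma follows, because a power of the Frobenius of $\cT_R$ factors through its reduction. If $Q$ is the closed point, there is nothing to prove.

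Otherwise, let $Q'\to Q$ be a power of Frobenius so large that $S=(\cT_Q\times_QQ')_{\rm red}$ has geometrically reduced fibers over the generic points of $Q'$. The map $S\to\cT_Q$ is a finite universal homeomorphism, so a power of the Frobenius of $\cT_Q$ factors through it. It thus suffices to show that $S$ is good.

By \eqref{eq:H1}, the finitely generated $R$-module $H^1(S,\cO)$ is killed by some $a\in\fm$ that vanishes identically on no component of $Q$. Let $S'\subset S$ be the closure of $\{a\neq0\}$. Since $S$ is reduced, multiplication by $a^N$ identifies $\cO_{S'}$ with $a^N\cO_S$ for every $N\geq1$. Choose $c$ such that $a^c$ kills $H^1(S',\cO)$ and all the $a$-power torsion in $H^2(S',\cO)$.

Take a finite affine \'etale cover of $S$. The family $\cU$ is trivial over the completion of each chart, since $\Sigma'$ is smooth and affine. By induction, the reduced zero locus of $a$ in $S$ is good. After a Frobenius pullback, we can therefore choose the local trivializations so that they agree over this locus. As $u$ is \'etale, the transition maps are determined by their effect $u\mapsto u+\varphi_{\alpha\beta}$ on $u$. The coefficients of $\varphi_{\alpha\beta}$ lie in the radical of $(a)$, and each further Frobenius pullback raises them to the $p$-th power. We may thus assume that $\varphi=a^N\psi$ with $N>2c$.

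View $\psi$ as a $1$-cochain in the \v Cech complex of the completed structure sheaf of $S'\times\Sigma'$, with differential $\partial$. This complex has no $a$-torsion. By the theorem on formal functions, its cohomology is obtained from $H^*(S',\cO)$ by a flat base change, so the constant $c$ works for it as well.

Modulo $a^{2N}$, transition maps compose by adding the $\varphi_{\alpha\beta}$. Hence $\partial\psi=a^N\eta$ for some cocycle $\eta$. The class of $\eta$ is $a$-power torsion, so $a^c\eta=\partial\xi$. Then $\psi-a^{N-c}\xi$ is a cocycle, so $a^c(\psi-a^{N-c}\xi)=\partial\chi$ for some $\chi$. In other words,
\[
\varphi=a^{N-c}\,\partial\chi+a^{2N-c}\xi .
\]
Changing the local trivializations by $a^{N-c}\chi$ produces transition maps that are trivial modulo $a^{2N-2c}$. Since $2N-2c>N$, we can repeat this indefinitely, with no further Frobenius pullback. The corrections converge $\fm$-adically to a global trivialization.
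\end{proof}

\subsection*{Capping}
Let $P=\prod_i\Mb_{h_i,m_i}$ and $P^\circ=\prod_iM_{h_i,m_i}$. Let $\partial_P$ and $\partial_Y$ be effective Cartier divisors supported on $P\setminus P^\circ$ and $\Mb_{g,2}\setminus Y$ respectively. Let $T$ and $T_R$ be the coarse spaces of $\cT$ and $\cT_R$. They are projective over their bases, and their formation commutes with base change by tameness.

\begin{lem}\label{lem:retract}
There is a morphism $\rho:T_R\to P$ which is finite on the closed fiber, such that the ideal of $\rho^*\partial_P$ contains a power of the ideal of $\partial_Y$.
\end{lem}

\begin{proof}
Let $\cC$ be the pullback of the universal curve by the power of Frobenius in Lemma~\ref{lem:trivial}, and fix a trivialization of $\cU$. We keep the name $\Sigma$ for the twisted constant curve. For each point of $\Sigma$ where an unmarked piece is attached, choose a uniformizer $w$ in the function field of $\Sigma$.

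Let $\Spec O$ be \'etale over an infinitesimal neighborhood of $F$. Consider a small affine neighborhood of one of the attaching nodes in $\cC$ over $O$, and let $\widehat{\mathcal B}$ be the completion of its coordinate ring along the unmarked piece. The trivialization of $\cU$ identifies the punctured formal neighborhood of the node on the marked branch with $\Spec O(\!(w)\!)$. Indeed, the functions on $\cC$ and those on the constant family agree modulo nilpotents, so they define the same topology there. Define $\mathcal B'$ by the exact sequence
\[
0\to\mathcal B'\to\widehat{\mathcal B}\oplus O[w,w^{-1}]\to O(\!(w)\!)\to0 .
\]
The map on the right is onto because it is onto modulo nilpotents. All three terms are therefore flat over $O$, and $\mathcal B'$ commutes with reduction. Modulo nilpotents, $\mathcal B'$ is the coordinate ring of the given part of the unmarked piece with an affine line attached at the node. The completion of $\mathcal B'$ along the unmarked piece is again $\widehat{\mathcal B}$.

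Glue these charts to the part of $\cC$ supported on the unmarked pieces away from the attaching nodes, and to the charts $\Spec O[w^{-1}]$. For each $i$, we get a flat family of nodal curves of genus $h_i$, in which the marked component has been replaced with $m_i$ copies of $\PP^1$. Marking $w=1$ and $w=\infty$ on each copy makes the family stable. Forgetting the points $w=1$ then gives a morphism to $\sMb_{h_i,m_i}$.

The construction is compatible with \'etale localization and with restriction to smaller neighborhoods of $F$. It therefore defines a morphism $\widehat T_R\to P$, which is algebraic by Grothendieck's existence theorem. On $F$, it is a power of Frobenius followed by the map to the coarse space, so it is finite on the closed fiber.

The nodes that survive in the final curves are the internal nodes of the unmarked pieces, and capping does not change their smoothing parameters. Locally, $\rho^*\partial_P$ is thus defined by a monomial in these parameters, with bounded exponents. The node that defines $\Delta$ lies on the marked component, so each internal node defines a boundary divisor other than $\Delta$. This gives the inclusion of ideals on every infinitesimal neighborhood, with a fixed power, and hence on $T_R$.
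\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fiber}]
Morphisms to $P$ that satisfy the inclusion of ideals in Lemma~\ref{lem:retract} form a functor that is locally of finite presentation. By Artin approximation \cite{Artin}, there is such a morphism $T\times_ZZ'\to P$ over an affine \'etale neighborhood $Z'$ of $z$, which agrees on the closed fiber with the ones we constructed. After shrinking $Z'$, the proper map $T\times_ZZ'\to Z'\times P$ is finite.

Let $T^\circ\subset T\times_ZZ'$ be the preimage of $Y$. It is the complement of a locally principal divisor and it maps into $Z'\times P^\circ$, so the morphism $T^\circ\to P^\circ$ is affine. On the other hand, $T^\circ\to Y\times_ZZ'$ is finite and surjective. Lemma~\ref{lem:formal} gives
\[
\delta(Y\times_ZZ')=\delta(T^\circ)\leq\delta(P^\circ)\leq\sum_i\delta(M_{h_i,m_i}).\qedhere
\]
\end{proof}

\section{The induction}\label{sec:conclusion}

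\subsection*{Large characteristic}
The next statement contains Theorem~\ref{thm:charp}, since coherent cohomology commutes with extension of the ground field.

\begin{thm}\label{thm:delta}
If $p$ satisfies the conditions of Section~\ref{sec:contraction}, then $\delta(M_g)\leq g-2$ and $\delta(M_{g,n})\leq g-1$ for all $n\geq1$.
\end{thm}

\begin{proof}
The conditions on $p$ for genus $g$ imply those for smaller genera. By induction and \eqref{eq:points}, we may assume that $\delta(M_{h,m})\leq\max(h-1,0)$ for $h<g$ and $m\geq1$.

For a closed point $z\in Z^+$, let $c(z)=\sum_i\delta(M_{h_i,m_i})$ be the bound in Proposition~\ref{prop:fiber}. If $z\neq z_0$, then every $h_i$ is less than $g$. In that case, $c(z)\geq b\geq1$ forces $\sum_ih_i\geq b+1$, and so $z\in Z_{g-b-1}$ by \eqref{eq:genus}. The remaining point $z_0$ belongs to $Z_0$ and has $c(z_0)=\delta(M_{g,1})=\delta(M_g)+1$.

We can therefore apply Lemma~\ref{lem:formal}(d) to $Y\to Z^+$ with
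\[
T_b=\begin{cases}
Z^+=Z_g&\text{if } b=0,\\
Z_{g-b-1}&\text{if } 1\leq b\leq g-1,\\
\{z_0\}&\text{if } g\leq b\leq\delta(M_g)+1,
\end{cases}
\]
and with $T_b$ empty otherwise. Together with Proposition~\ref{prop:base} and \eqref{eq:Y}, this yields
\[
\delta(M_g)+2=\delta(Y)\leq\max\bigl(g,\ \delta(M_g)+1\bigr).
\]
Since $\delta(M_g)$ is finite, it is at most $g-2$. The bound for $M_{g,n}$ follows from \eqref{eq:points}.
\end{proof}

\subsection*{Characteristic zero}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $M$ be $M_g$ or $M_{g,n}$ over $\mathbb C$, and let $V$ be affine. A constructible sheaf of $\F_\ell$-vector spaces on $M\times V$ comes from an \'etale sheaf with the same cohomology. The variety $V$ and this sheaf are defined over a finitely generated ring $R\subset\mathbb C$ containing $1/\ell$. After shrinking $\Spec R$, the coarse moduli space commutes with base change, and by \cite[Th\'eor\`eme 1.9]{Deligne} the cohomology and the dimension of the support are the same on all geometric fibers. As $\Spec R$ has points of arbitrarily large characteristic, the bounds on $\ex(M)$ in Theorem~\ref{thm:delta} hold over $\mathbb C$, for every $\ell$.

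If the stalks of $\cF$ are finitely generated abelian groups, then so is $H^i(M,\cF)$. Its reduction modulo $\ell$ embeds in $H^i(M,\cF\otimes^L\F_\ell)$. That group vanishes in the stated range, because the complex lies in degrees $-1$ and $0$. Since $\ell$ is arbitrary, $H^i(M,\cF)=0$.

If the coefficients form a field, then $\cF$ is described by finitely many matrices relative to a triangulation, so it is defined over a finitely generated subring. After inverting one element, we may assume that the stalks and the cohomology groups are free over this subring. Reduction modulo a maximal ideal preserves their ranks and produces a sheaf over a finite field, for which the result is known.
\end{proof}

Corollary~\ref{cor:sub} follows from this and (A), with the same reduction of coefficients. The theorem also extends to partial compactifications, in the form anticipated in \cite{RV,Lo12}.

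\begin{cor}
Over $\mathbb C$, the open subset of $\Mb_{g,n}$ consisting of curves with at most $r$ components of geometric genus zero has excess at most $g-1+r$. In particular, the moduli space of curves of compact type has excess at most $2g-3$.
\end{cor}

\begin{proof}
A stratum with $e$ nodes is \'etale locally the zero set of $e$ functions, so by (A) the functor $\iota^!$ for its inclusion sends $\pD^{\leq0}$ into $\pD^{\leq e}$. The stratum is a finite quotient of a product of moduli spaces of genera $h_v$, so its excess is at most $\sum_v\max(h_v-1,0)$. By Euler's formula, adding $e$ to this sum gives $g-1$ plus the number of $v$ with $h_v=0$. Filtering by strata proves the bound for any open union of strata with at most $r$ such components. An unpointed stable curve of compact type has at most $g-2$ of them.
\end{proof}

\subsection*{Questions}
Positive characteristic was needed for the contraction $f$ and for Lemma~\ref{lem:trivial}. Constructible cohomology survives the return to characteristic zero, but the vanishing of coherent cohomology on an open variety need not.

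\begin{question}
Is $\cd(M_g)=g-2$ in characteristic zero?
\end{question}

Our argument applies a spectral sequence at two places where an actual covering would require gluing sections.

\begin{question}
Is $M_g$ a union of $g-1$ affine open sets in large characteristic?
\end{question}

Finally, a positive answer to the next question would provide the Morse function that the systole fails to be.

\begin{question}
Does $M_g$ admit a smooth exhaustion function whose Levi form has at most $g-2$ non-positive eigenvalues at every point?
\end{question}

\end{document}
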